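\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{Conditions}{Conditions}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bN}{\mathbf{N}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sech}{sech}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title[Cloaking by smooth bounded isotropic media]{Acoustic cloaking of arbitrary objects in three dimensions by smooth, bounded and isotropic media at high frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Can an object in $\R^3$ be hidden from all directions by an isotropic medium whose parameters do not degenerate as the accuracy improves? At a fixed frequency, this is excluded by uniqueness in inverse scattering. For rays, boundary rigidity is an obstruction. We show that it is nevertheless possible for waves as the wave number $k$ tends to infinity. Our media have constant density and a positive refractive index that converges in $C^\infty$. The limit differs from free space only in two small balls, which resonate and hide each other together with the object.
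\begin{enumerate}
\item With an exponentially weak absorption, one and the same medium reduces the far field of every passive object in the unit ball to $e^{-\Lambda k}$, in all directions. The rate $\Lambda$ can be prescribed.
\item Exponential invisibility also holds with no absorption, for all values of a real tuning parameter outside a set of exponentially small measure.
\end{enumerate}
\end{abstract}

\maketitle

\section{Introduction and statement of the results}

A cloak is a medium that makes an object, and itself, invisible to incoming waves. The exact cloaks of transformation optics \cite{GLU,PSS} are anisotropic and singular, and much work has gone into removing these two features. The design of isotropic cloaks is among the open problems listed in \cite[Section 7]{LU}. The authors of \cite{ULS}, who design isotropic cloaks for restricted directions of incidence, report that no route to an omnidirectional one is known. In this work, we construct three dimensional, omnidirectional approximate cloaks from a scalar refractive index that is positive, smooth and bounded. All the bounds stay uniform while the scattered field tends to zero and the object becomes arbitrarily many wavelengths large.

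\bigskip

Let $\Omega$ be the unit ball of $\R^3$, in which the object is placed. The medium outside has constant mass density and refractive index $n$, that is, $n^{-1/2}$ is the relative speed of sound. We take $n=1$ for $|x|\le 9/8$ and for large $|x|$. Given a wave number $k>0$ and a direction $\theta\in\Sp$, the total field satisfies
\begin{equation}\label{model}
\begin{cases}
\Delta u+k^2n\,u=0 \quad\text{in }\R^3\setminus\overline\Omega,\\[2pt]
u=e^{ikx\cdot\theta}+u^s,\qquad \partial_ru^s-iku^s=o(1/|x|)\quad\text{as }|x|\to\infty .
\end{cases}
\end{equation}
The far field $u^\infty$ is defined by
\[
u^s(x)=\frac{e^{ik|x|}}{|x|}\,u^\infty(\hat x,\theta)+O(|x|^{-2}),\qquad \hat x=x/|x| .
\]
About the object we assume only that it is \emph{passive}, meaning that it emits no energy:
\begin{equation}\label{passive}
\Im\int_{|x|=9/8}\overline u\,\partial_ru\,dS\le0 .
\end{equation}
This holds for the following objects, which we call \emph{standard}:
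\begin{enumerate}
\item penetrable bodies of index $1+q$, where $q\in L^\infty(\Omega)$ and $\Im q\ge0$;
\item sound-soft or sound-hard Lipschitz obstacles in $\Omega$ with connected complement.
\end{enumerate}
The cloak may be designed for the given frequency, but we require that it does not degenerate.

\begin{Conditions}
The indices, one for each large $k$, equal $1$ for $|x|\le9/8$ and outside a fixed ball. Their imaginary parts are nonnegative, their real parts are bounded below by a fixed positive constant, and for every $m$ they form a bounded set in $C^m(\R^3)$.
\end{Conditions}

Two classical facts speak against cloaking under these conditions. First, at a fixed $k$, compactness and the uniqueness theorem of \cite{Na,No} show that such a bounded set of media cannot make the far field of a body $q\neq0$ arbitrarily small. One has therefore to let $k$ grow. Second, as $k\to\infty$, one expects waves in these media to follow rays, and a smooth metric with the Euclidean boundary travel times is flat \cite{Gr}. Our first result shows that this second obstruction does not apply to waves.

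\begin{theorem}\label{main}
Let $\Lambda>0$. There are $k_0$ and, for $k\ge k_0$, real functions $n_k$ and $\sigma_k\ge0$ such that the indices $n_k+i\sigma_k$ satisfy the {\bf Conditions} and have the following properties.
\begin{enumerate}
\item The functions $n_k$ converge in every $C^m$ to a smooth positive function $n_*\not\equiv1$. It equals $1$ outside two balls of radius $1/4$ and is radial in each of them. Moreover,
\[
\|\sigma_k\|_{C^m}\le C_me^{-\Lambda k},
\]
and $n_k-n_*$ obeys the same bound along a sequence $k\to\infty$ with bounded gaps.
\item Every solution of \eqref{model}, \eqref{passive} with $n=n_k+i\sigma_k$ satisfies
\begin{equation}\label{invisible}
|u^\infty(\hat x,\theta)|\le e^{-\Lambda k}\qquad\text{for all }\hat x,\theta\in\Sp .
\end{equation}
\end{enumerate}
Neither the medium nor $k_0$ depends on the object.
\end{theorem}

Regularized transformation cloaks with an absorbing layer also give bounds independent of the object \cite{KOVW}, and they do so at all frequencies \cite{NV}. They are anisotropic. Isotropic approximate cloaks were obtained by homogenization in \cite{GKLU}. In all these constructions the material parameters degenerate as the error tends to zero; see \cite{HOJJ} for the limits that bounded parameters impose on transformation cloaks. The isotropic designs of \cite{Le,CLT} are two dimensional and have singular indices. Passive cloaking at a distance was achieved in \cite{MN,LCZC}, with negative materials. To our knowledge, no three dimensional cloak satisfying the above conditions was known, even for a single object and with $o(1)$ in place of $e^{-\Lambda k}$.

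\bigskip

For a given object, the absorption can be replaced by a real perturbation of the same size.

\begin{theorem}\label{lossless}
Let $n_k,\sigma_k$ be as in Theorem \ref{main}, let $k\ge\max(k_0,10^3)$, and place any standard object in $\Omega$. Denote by $u_t^\infty$ the far field when the cloak has the real index $n_k+t\sigma_k$. Then
\[
\int_{-1}^1\|u_t^\infty\|^2_{L^2(\Sp\times\Sp)}\,dt\le e^{-\Lambda k}.
\]
In particular, $\|u_t^\infty\|_{L^2(\Sp\times\Sp)}\le e^{-\Lambda k/3}$ for all $t\in[-1,1]$ outside a set of measure at most $e^{-\Lambda k/3}$.
\end{theorem}

The exceptional set may depend on the object. This parallels the resonant objects that defeat lossless transformation cloaks, see \cite{GKLU,KOVW}.

\bigskip

Some comments on the method and on its limits are in order.
\begin{enumerate}
\item In three dimensions the scattering matrix has about $k^4$ significant entries, whereas the index has about $k^3$ degrees of freedom at the scale of the wavelength. So we do not try to correct the entries one by one. Instead, each of the two balls produces an almost non-radiating multipole field that cancels the incident wave near the other ball. One of these fields also cancels it near the object.

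\item Each ball must dispose of the high order part of the field that it receives from the other. For this purpose it contains a reduced copy of free space. Resonant layers transmit the ball's own field to the copy multiplied by a large factor $c$, and the foreign field multiplied by $c^{-1}$. The foreign field is then cut off in the copy, along a surface at each point of which one of the two fields is extremely small.

\item Several ingredients come from earlier work. Cancelling a wave by multipoles obtained from Green's formula is the idea of active exterior cloaking \cite{GMO,GMOS}, and we move the poles as in Runge's theorem. An internal image of the exterior appears in \cite{LCZC}. The use of absorption to obtain bounds independent of the object is from \cite{KOVW,NV}. Our layers are pieces of Maxwell's fish eye, whose degenerate spectrum is also used in \cite{CLT}. We tune them with a classical identity for squared eigenfunctions, cf.\ \cite{PT}.

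\item The contrast of $n_*$ and the distance between the balls are very large constants, and $n_*$ takes values below $1$. The medium is tuned to the frequency with exponential precision. We claim neither a broadband effect nor that the single medium $n_*$ is invisible.
\end{enumerate}

\section{An application to imaging at high frequencies}

The reconstruction of $n$ from data at one frequency is expected to become more stable as $k$ grows. For boundary data, the estimate of \cite{NUW} consists of a Lipschitz term with a constant of order $e^{Ck^2}$ and a remainder that tends to zero as $k\to\infty$. Its authors expect some exponential growth to be unavoidable when rays can be trapped. Our media show that, for far field data, such growth is needed already to decide whether there is any scatterer at all.

\begin{corollary}\label{detection}
For every $\Lambda>0$ there is a set $\mathcal N$ of real indices, equal to $1$ outside a fixed ball, uniformly positive and bounded in every $C^m$, with the following property. Suppose that, for some $s\in\R$ and $\alpha>0$,
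\[
\|n-1\|_{H^s(\R^3)}\le C(k)\,\|u^\infty\|_{L^2(\Sp\times\Sp)}^{\alpha}+o(1)\qquad\text{as }k\to\infty,
\]
uniformly in $n\in\mathcal N$. Then $\liminf_{k\to\infty}e^{-\alpha\Lambda k}C(k)>0$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{lossless} with $3\Lambda$ and with $q=0$. It gives $t_k\in[-1,1]$ such that the far field of $n_k+t_k\sigma_k$ at the wave number $k$ has norm at most $e^{-\Lambda k}$. Let $\mathcal N$ consist of these indices for large $k$. Their distances to $1$ tend to $\|n_*-1\|_{H^s}>0$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We first reduce the theorem to the construction of a test function. We then build the multipole fields, next the resonators, and finally the test function itself.

Throughout, $L:=\beta k$, where $\beta$ is a large constant. We write $X\lesssim Y$ if $X\le Ck^CY$ for all large $k$, with $C$ independent of $k$, of the directions and of the object. A \emph{free solution} is a solution of $(\Delta+k^2)f=0$. By interior estimates, a free solution bounded by $Y$ on a fixed open set has gradient $\lesssim Y$ on fixed compact subsets. We use this without further comment.

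\subsection{Reduction to a test function}

\begin{proposition}\label{test}
For every sufficiently large $\beta$ there exist
\begin{enumerate}
\item a function $n_*$ as in Theorem \ref{main}, whose two balls lie in $\{|x|>2\}$, a sequence $\mathcal K$ tending to infinity with bounded gaps, and real functions $n_k$, $k\in\mathcal K$, equal to $1$ outside these balls, with $\|n_k-n_*\|_{C^m}\le C_me^{-L}$;
\item finitely many compact sets $K_i$ and bounded open sets $U_i$, independent of $k$, with $K_i\subset U_i\subset\{|x|>9/8\}$, and numbers $\gamma_i=\gamma_i(k)\ge1$,
\end{enumerate}
for which the following holds. For each $k\in\mathcal K$ and each plane wave $v$ of wave number $k$ and modulus one, there is $\Psi\in C^\infty(\R^3)$ with $\Psi=0$ for $|x|\le5/4$ and $\Psi=v$ for large $|x|$, such that $\rho:=(\Delta+k^2n_k)\Psi$ is supported in $\bigcup_iK_i$ and
\begin{equation}\label{product}
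|\Psi|\lesssim\gamma_i\ \text{ on }U_i,\qquad |\rho|\lesssim e^{-L/4}\gamma_i^{-1}\ \text{ on }K_i .
\end{equation}
\end{proposition}

Let us deduce the theorem. Take $\beta\ge5\Lambda$, and first let $k\in\mathcal K$. Fix $\zeta_i\in C_c^\infty(U_i)$ with $0\le\zeta_i\le1$ and $\zeta_i=1$ on $K_i$, and set
\[
W:=e^{-L/4}\sum_i\gamma_i^{-2}\zeta_i,\qquad \sigma_k:=k^{-2}W .
\]
Then $\|\sigma_k\|_{C^m}\le C_me^{-L/4}$, and \eqref{product} gives
\begin{equation}\label{cost}
\int_{\bigcup K_i}\frac{|\rho|^2}{W}+\int W|\Psi|^2\lesssim e^{-L/4}.
\end{equation}
Let $u$ solve \eqref{model}, \eqref{passive} with $n=n_k+i\sigma_k$. On any large sphere $\partial B$ we have, see \cite{CK},
\begin{equation}\label{farfield}
4\pi u^\infty(\hat x,\theta)=\int_{\partial B}(u^s\partial_rv-v\,\partial_ru^s)\,dS,\qquad v(y)=e^{-ik\hat x\cdot y},
\end{equation}
and $u^s$ may be replaced by $u$ in this integral. It follows that the flux $\Im\int_{\partial B}\overline u\,\partial_ru$ equals $k\|u^\infty(\cdot,\theta)\|^2_{L^2}-4\pi\Im u^\infty(\theta,\theta)$. By Green's formula and \eqref{passive},
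\begin{equation}\label{optical}
\int W|u|^2+k\|u^\infty(\cdot,\theta)\|^2_{L^2(\Sp)}\le4\pi\Im u^\infty(\theta,\theta).
\end{equation}
Now let $\Psi$ be the test function of the plane wave $v$ in \eqref{farfield}. Since $\Psi$ vanishes near the object, Green's formula gives
\[
4\pi u^\infty(\hat x,\theta)=\int u\,(\rho+iW\Psi).
\]
The Cauchy--Schwarz inequality, \eqref{cost} and \eqref{optical} yield
\[
|u^\infty(\hat x,\theta)|\lesssim e^{-L/8}\,|u^\infty(\theta,\theta)|^{1/2}.
\]
Taking the supremum over $\hat x$, we obtain $|u^\infty|\lesssim e^{-L/4}$.

For a general large $k$, let $k'$ be the smallest element of $\mathcal K$ with $k'\ge k$, and put $\vartheta=k/k'$. Then $\vartheta\le1$ and $\vartheta\to1$. Define $n_k(x)=n_{k'}(\vartheta x)$ and $\sigma_k(x)=\sigma_{k'}(\vartheta x)$. If $u$ solves \eqref{model}, \eqref{passive} at the wave number $k$, then $u(\cdot/\vartheta)$ does so at $k'$, because the flux is conserved where $n=1$. Its far field is $\vartheta u^\infty$. As $\beta/4>\Lambda$, Theorem \ref{main} follows.

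\subsection{Two fields that cancel the incident wave}

Given a center $z$, we write $x-z=r\omega$ with $\omega\in\Sp$. We denote by $Y_l$ a spherical harmonic of degree $l$, by $\|Y_l\|$ its maximum norm, and by $\Pi_l^z$ the projection on degree $l$ in the variable $\omega$. On $L^\infty(\Sp)$ this projection has norm at most $2l+1$. We normalize the spherical Bessel and Hankel functions by
\[
J_l(r)=\frac{(2l+1)!!}{k^l}\,j_l(kr),\qquad H_l(r)=\frac{ik^{l+1}}{(2l-1)!!}\,h^{(1)}_l(kr),\qquad N_l=\Re H_l .
\]
Then $r^2(J_l'H_l-J_lH_l')=2l+1$, and
\[
H_l'=\frac lrH_l-(2l+1)H_{l+1},\qquad J_l'=\frac lrJ_l-\frac{k^2}{2l+3}J_{l+1}.
\]
We shall use the bounds
\begin{equation}\label{bessel}
|J_l|\le r^l,\qquad r^{-l-1}\le|H_l|\le e^{kr}r^{-l-1},\qquad |\Im H_l|\le k\Big(\frac{ek}{l}\Big)^{2l}r^l\quad(l\ge1).
\end{equation}
The first and the last follow from $|j_l(x)|\le x^l/(2l+1)!!$. The upper bound on $H_l$ follows from the formula $r^{l+1}H_l=e^{ikr}\sum_{j\le l}c_{lj}(-ikr)^j/j!$, in which $c_{lj}=\prod_{p<j}\frac{2l-2p}{2l-p}\in(0,1]$. The lower bound holds because $|r^{l+1}H_l|^2$ is a polynomial in $r^2$ with positive coefficients and constant term $1$. For these facts see \cite[\S\S10.14, 10.49]{DLMF}.

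We record two consequences. If $f=\sum H_lY_l$ is a radiating free solution in $r\ge\varrho$, then
\begin{equation}\label{outgoing}
\|Y_l\|\le(2l+1)\varrho^{l+1}\sup_{r=\varrho}|f| .
\end{equation}
If $f=\sum J_lY_l$ is a free solution in $r\le\varrho$, with $1\le\varrho\le2$, then taking the Wronskian with $H_l$ gives
\begin{equation}\label{regular}
\|Y_l\|\le C(l+1)e^{2k}\varrho^{-l}\sup_{r=\varrho}(|f|+|\nabla f|).
\end{equation}

Let $\mathcal M(z,\ell)$ be the set of sums $\sum_{l\le\ell}H_lY_l$, centered at $z$, with $\|Y_l\|\le e^\ell$. The next lemma moves a pole at a cost that is linear in $\ell$.

\begin{lemma}\label{poles}
Let $O\subset\R^3$ be bounded, open and connected, let $z\in O$, let $K\subset O$ be compact and let $B$ be a ball. There is $C\ge1$ such that, for all $\ell\ge k\ge1$, $y\in K$ and $\psi\in\mathcal M(y,\ell)$, some $\tilde\psi\in\mathcal M(z,C\ell)$ satisfies $|\psi-\tilde\psi|\le e^{-\ell}$ on $B\setminus O$.
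\end{lemma}

The proof is in the appendix. We now fix the geometry in terms of a constant $a\ge100$. Put
\[
o_+=0,\qquad o_-=-ae_1,\qquad z_\pm=o_\pm\pm4e_3,\qquad y_\pm=o_\mp\pm7e_3 .
\]
The resonators will be centered at $z_\pm$, and the $y_\pm$ are auxiliary poles. Define the open sets
\[
Z=\{|x|<4a:\ |x_3|<3\ \text{ or }\ |x|>3a/2\},\qquad Z_\pm=\{x\in Z:\ |x-y_\pm|>a/3\}.
\]
Then $Z=Z_+\cup Z_-$, the ball $B(0,2)$ lies in $Z_+$, and the shell $3a/2<|x|<4a$ lies in $Z_+\cap Z_-$.

\begin{proposition}\label{fields}
There are absolute constants $a$, $D\ge1$, $C_2\ge1$ and $\kappa>0$ with the following property. Let $\beta$ be large, let $l_0:=\kappa L$, and let $v$ be a plane wave. For large $k$ there are sums
\[
\varphi_\pm=\sum_{l_0\le l\le C_2L}N_lY_l^\pm,\qquad \|Y_l^\pm\|\lesssim e^{C_2L},
\]
centered at $z_\pm$, such that
\begin{gather}
|\varphi_\pm|\lesssim e^{DL}\ \text{ on }Z,\qquad |\varphi_\pm|\lesssim e^{-(D+1)L}\ \text{ on }Z_\pm,\label{size}\\
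|\varphi_\mp+v|\lesssim e^{-L/4}\ \text{ on }B(o_\pm,6),\qquad \Pi_l^{z_\pm}(\varphi_\mp+v)=0\ \text{ near }z_\pm\text{ for }l<l_0.\label{cancel}
\end{gather}
\end{proposition}

\begin{proof}
We construct $\varphi_+$; the other case is the same. Write $o=o_-$, $y=y_+$ and $z=z_+$. We assume $\beta\ge100a$, so that $e^{7ak}\le e^{L/10}$. Let $f$ be an entire free solution with $|f|\le1$ on $B(o,8)$.

\smallskip
\emph{Step 1: a multipole at $y$.} Green's formula on the sphere $\partial B(o,7)$ represents the function equal to $f$ inside and to $0$ outside as an integral of monopoles and dipoles with densities $\lesssim1$. Approximate the integral by a Riemann sum. To each monopole and dipole apply Lemma \ref{poles} with $\ell=L$, with the shell $6<|x-o|<8$ as $O$, and with $B=B(o,24)$. We obtain an absolute constant $C_1$ and a sum $\psi=\sum_{l\le C_1L}H_lY_l$, centered at $y$, with $\|Y_l\|\lesssim e^{C_1L}$ and
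\[
|\psi-f|\lesssim e^{-L}\ \text{ on }B(o,6),\qquad |\psi|\lesssim e^{-L}\ \text{ on }\partial B(y,16).
\]
By \eqref{outgoing}, we also have $\|Y_l\|\lesssim e^{-L}16^l$. Let $\psi_0$ be the part of $\psi$ of degrees $l\ge L/10$. On $B(o,6)$, the discarded part is $\lesssim e^{-L}e^{13k}16^{L/10}\le e^{-L/2}$. With $D:=C_1+1$, we get from \eqref{bessel} that, in $B(0,5a)$,
\[
|\psi_0|\lesssim e^{DL}\ \text{ if }|x-y|\ge1,\qquad |\psi_0|\lesssim(48/a)^{L/10}\ \text{ if }|x-y|\ge a/3 .
\]
Since $D$ does not depend on $a$, we may now fix $a:=48e^{10(D+2)}$. The last bound becomes $e^{-(D+2)L}$.

\smallskip
\emph{Step 2: moving the pole to $z$.} The connected open set
\[
O=\{x_3>3,\ |x|<3a/2\}\setminus\overline{B(o,6)}
\]
contains $y$ and $z$. The set $Z\cup B(o,6)$ is disjoint from $O$, and its distance to $y$ and to $z$ is at least $1$. Lemma \ref{poles} with $\ell=(D+2)L$ gives an absolute constant $C_2$ and $\psi_1=\sum H_lY'_l\in\mathcal M(z,C_2L)$ with $|\psi_1-\psi_0|\le e^{-(D+2)L}$ on $B(0,5a)\setminus O$. Applying \eqref{outgoing} on $\partial B(z,3a)$, we find
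\[
\|Y'_l\|\lesssim e^{-(D+2)L}(3a)^l .
\]
Define $\kappa$ by $(3a)^\kappa=e^{1/10}$, and put $Pf:=\sum_{l\ge l_0}N_lY'_l$. For $1\le|x-z|\le7a$, the terms of $\psi_1$ with $l<l_0$ are $\lesssim e^{-(D+2)L+L/5}$. If $\kappa\beta\ge18a$, then \eqref{bessel} gives $|\Im H_l|\,(3a)^l\le k2^{-l}$ there for $l\ge l_0$. Hence $|Pf-\psi_0|\lesssim e^{-(D+1)L}$ on $Z\cup B(o,6)$. So $Pf$ has the form and the bounds \eqref{size} required of $\varphi_+$, and $|Pf-f|\lesssim e^{-L/2}$ on $B(o,6)$. By scaling, we define $Pf$ for every entire free solution $f$, with all bounds multiplied by $\sup_{B(o,8)}|f|$. We do not need $P$ to be linear.

\smallskip
\emph{Step 3: exact cancellation of the low degrees.} For a free solution near $z_-$, let $\Pi$ give the part of degrees $l<l_0$ of its expansion at $z_-$. This part is an entire free solution. Note that $B(z_-,2)\subset B(o,6)$ and $B(o,8)\subset B(z_-,12)$. By \eqref{regular} with $\varrho=1$, and since $12^{l_0}\le e^{L/10}$, we have for large $k$
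\[
\sup_{B(o,8)}|\Pi(f-Pf)|\le e^{-L/4}\sup_{B(o,8)}|f| .
\]
Put $f_0=-v$, $f_{j+1}=\Pi(f_j-Pf_j)$ and $\varphi_+=\sum_{j\ge0}Pf_j$. The series converges geometrically in a finite dimensional space. This gives \eqref{size} and the first part of \eqref{cancel}. The second part follows by summing the identities $\Pi Pf_j=\Pi f_j-\Pi f_{j+1}$.
\end{proof}

We next isolate the field that each resonator has to dispose of. Put
\[
l_*:=l_0/2000,\qquad l_1:=3(3C_2+2)L,
\]
and
\[
F_\pm:=\varphi_\mp+\sum_{l\ge l_*}\Pi_l^{z_\pm}v .
\]
This is a free solution away from $z_\mp$. Write its expansion at $z_\pm$ as $\sum_lJ_l\widetilde Y_l^\pm$, and let $E_\pm:=\sum_{l\le l_1}J_l\widetilde Y^\pm_l$, which is entire. For $r\le7a$ we have
\[
|\Pi_l^{z_\pm}v|\le(2l+1)|j_l(kr)|\le(2l+1)(10ak/l)^l .
\]
The ratio $l_*/L$ is an absolute constant, whereas $l_*/k\to\infty$ as $\beta\to\infty$. We fix $\beta$ so large that $(10ak/l_*)^{l_*}\le e^{-(D+1)L}$. Then \eqref{size} gives
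\begin{equation}\label{Fsize}
|F_\pm|\lesssim e^{DL}\ \text{ on }Z,\qquad |F_\pm|\lesssim e^{-(D+1)L}\ \text{ on }Z_\mp .
\end{equation}
By \eqref{cancel}, $|F_\pm|\lesssim1$ on $B(z_\pm,2)$. Hence \eqref{regular} with $\varrho=7/4$ gives $\|\widetilde Y_l^\pm\|\lesssim e^{2k}$ and
\begin{equation}\label{tail}
|F_\pm-E_\pm|\lesssim e^{2k}(5/7)^{l_1}\le e^{-(3C_2+1)L}\qquad\text{on }B(z_\pm,5/4).
\end{equation}
Again by \eqref{cancel},
\begin{equation}\label{gap}
\widetilde Y_l^\pm=0\ \text{ for }l_*\le l<l_0,\qquad v+\varphi_\mp=\sum_{l\ge l_0}J_l\widetilde Y^\pm_l\ \text{ on }B(z_\pm,2).
\end{equation}
Finally, with $R:=6a$, \eqref{bessel} gives
\begin{equation}\label{own}
|\varphi_\pm|\lesssim e^{3C_2L}\qquad\text{for }1/4\le|x-z_\pm|\le R .
\end{equation}

\subsection{The resonators}

Let $n$ be radial and put $s=\log r$, up to an additive constant. Then $f(r)Y_l(\omega)$ solves $(\Delta+k^2n)u=0$ if and only if $U=r^{1/2}f$ solves
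\begin{equation}\label{ode}
U''=\big(\nu^2-k^2w(s)\big)U,\qquad \nu=l+\tfrac12,\qquad w=r^2n .
\end{equation}
We call $(U,U')$ the Cauchy data. Those of $J_l$ and $N_l$ at the radius $r$ are denoted by $\bJ_l(r)$ and $\bN_l(r)$, so that $\det(\bN_l(r),\bJ_l(r))=2l+1$. If $w$ is defined on $[0,T]$, let $\mathcal T_l(w)\in SL_2(\R)$ be the matrix that takes the Cauchy data at $0$ to those at $T$.

The next lemma says that exponentially small changes of one fixed layer produce arbitrary transfer matrices, for a whole range of degrees at once. It is proved in the appendix.

\begin{lemma}\label{layer}
Let $0<b_0<b_1$ and $R>0$. There is a sequence $\mathcal K$ tending to infinity with bounded gaps such that the following holds for every sufficiently large $\Gamma$. There are $T\le200\,\Gamma/b_0$ and a smooth positive function $w_*$ on $[0,T]$, equal to $R^2e^{2s}$ near $0$ and to $e^{2(s-T)}/16$ near $T$, with this property. For all large $k\in\mathcal K$ and all matrices
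\[
M_l\in SL_2(\R),\qquad \|M_l\|\le e^{\Gamma k},\qquad b_0k\le l\le b_1k,
\]
there is a smooth real $w$, equal to $w_*$ outside $[1,T-1]$, such that $\|w-w_*\|_{C^m}\le C_me^{-\Gamma k}$ and
\begin{align}
\|\mathcal T_l(w)-M_l\|&\le e^{-\Gamma k} &&\text{for }b_0k\le l\le b_1k,\label{band}\\
\|\mathcal T_l(w)\|&\le Ck\,e^{lT} &&\text{for }0\le l\le b_1k.\label{low}
\end{align}
The constants do not depend on $k$ or on the $M_l$.
\end{lemma}

We use the lemma with $b_0k=l_0$ and $b_1k=l_1$. Call a quantity \emph{moderate} if it is $\lesssim e^{Ck}$ with $C$ independent of $\Gamma$. For instance, $e^{CL}$ is moderate, and so are the coefficients of $\varphi_\pm$ and $E_\pm$, and the vectors $\bJ_l(r)$, $\bN_l(r)$ for $l\le l_1$ and $1/4\le r\le R$. Only finitely many moderate bounds occur below. We fix $\Gamma$ so large that each of them is $\lesssim e^{\Gamma k/100}$, and we set
\[
c:=e^{\Gamma k/2}.
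\]
Define $M_l^{(1)}$ and $M_l^{(2)}$ by
\begin{align*}
M^{(1)}_l\big(c\,\bN_l(R)\big)&=\bN_l(\tfrac14), & M^{(1)}_l\big(c^{-1}\bJ_l(R)\big)&=\bJ_l(\tfrac14),\\
M^{(2)}_l\big(c^{-3/2}\bJ_l(R)\big)&=\bN_l(\tfrac14), & M^{(2)}_l\big(-c^{3/2}\bN_l(R)\big)&=\bJ_l(\tfrac14).
\end{align*}
These matrices are real, have determinant one, and have norm at most $e^{\Gamma k}$ for large $k$. They do not depend on $v$. Let $w^{(1)},w^{(2)}$ be the corresponding profiles and let $\mu:=4Re^T$. With $r=|x-z_\pm|$, define
\[
n_k=\begin{cases}
r^{-2}w^{(1)}(T+\log4r), & R/\mu\le r\le1/4\quad\text{(the outer layer)},\\
\mu^2, & 1/(4\mu)\le r\le R/\mu\quad\text{(the copy)},\\
r^{-2}w^{(2)}(T+\log4\mu r), & R/\mu^2\le r\le1/(4\mu)\quad\text{(the inner layer)},\\
\mu^4, & r\le R/\mu^2\quad\text{(the core)},
\end{cases}
\]
and $n_k=1$ outside the two balls $B(z_\pm,1/4)$. Define $n_*$ in the same way from $w_*$. By the form of $w_*$ near the end points, these functions are smooth. They are positive for large $k$, and they satisfy part (1) of Proposition \ref{test}.

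The map $f\mapsto\mu^{1/2}f(z_\pm+\mu(x-z_\pm))$ takes free solutions on $1/4\le r\le R$ to solutions in the copy, and it preserves Cauchy data. We use it to describe functions in the copy, and we use its square in the core. Since $\mu$ does not depend on $k$, this has no effect on estimates written with $\lesssim$.

\subsection{Construction of the test function}

Fix smooth cut-off functions with values in $[0,1]$ as follows:
\[
\begin{array}{c|c|c}
 & \text{equal to $1$ on} & \text{supported in}\\ \hline
\eta_0 & |x|\le5/4 & |x|\le7/4\\
\eta_\infty & |x|\le2a & |x|\le3a\\
\eta_\pm & |x-z_\pm|\le1/2 & |x-z_\pm|\le1\\
\chi_\pm & \pm x_3\ge2,\ |x|\le2a & \pm x_3\ge1,\ |x|\le3a
\end{array}
\]
Note that $\chi_\pm=1$ on $B(z_\pm,2)$, that $\chi_\pm=0$ near $z_\mp$, and that $\supp\nabla\chi_\pm\subset Z$.

\smallskip
\emph{In the copy.} For $1/4\le r\le R$ we take
\begin{equation}\label{copy}
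\Psi=c\,\varphi_\pm+c^{-1}(1-\eta_\pm)(E_\pm-\chi_\pm F_\pm).
\end{equation}
This equals $c\varphi_\pm$ near $r=1/4$ and $c\varphi_\pm+c^{-1}E_\pm$ near $r=R$. Its residual is
\begin{equation}\label{copyres}
-c^{-1}[\Delta,\chi_\pm]F_\pm-c^{-1}[\Delta,\eta_\pm](E_\pm-F_\pm).
\end{equation}
Near both boundary spheres, \eqref{copy} is a solution containing finitely many degrees. We continue it through both layers as an exact solution, by \eqref{ode}.

\smallskip
\emph{In the core.} Inversion preserves distances in $SL_2(\R)$. So, by \eqref{band} and the choice of $M_l^{(2)}$, the Cauchy data at the boundary of the core are at most $c^{-1/2}$ times a moderate quantity. Hence their continuation to $R/4\le r\le R$, in the variable of the core, is $\lesssim e^{-\Gamma k/5}$. We multiply it by a fixed radial cut-off equal to $0$ for $r\le R/2$ and to $1$ for $r\ge3R/4$. This defines $\Psi$ in the core.

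\smallskip
\emph{Outside the resonators.} Let $G_\pm$ be the continuation of \eqref{copy} through the outer layer to $1/4\le r\le5/4$. We compare its Cauchy data at $r=1/4$, degree by degree, with those of
\[
\varphi_\pm+\sum_{l_0\le l\le l_1}J_l\widetilde Y_l^\pm .
\]
For $l_0\le l\le l_1$, by \eqref{band} and the choice of $M^{(1)}_l$, the difference is at most $ce^{-\Gamma k}$ times a moderate quantity. For $l_*\le l<l_0$, both vanish by \eqref{gap}. For $l<l_*$ we have $lT\le\Gamma k/10$, so by \eqref{low} the difference is at most $c^{-1}e^{\Gamma k/10}$ times a moderate quantity. Therefore the two functions differ by $\lesssim e^{-\Gamma k/3}$ on $1/4\le r\le5/4$. By \eqref{tail} and \eqref{gap}, the free solution
\[
d_\pm:=G_\pm-(v+\varphi_++\varphi_-)
\]
satisfies
\begin{equation}\label{defect}
|d_\pm|\lesssim e^{-(3C_2+1)L}\qquad\text{for }1/4\le|x-z_\pm|\le5/4 .
\end{equation}
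Outside the two resonators we put
\[
\Psi=(1-\eta_0)\big(v+\eta_\infty(\varphi_++\varphi_-)\big)+\eta_+d_++\eta_-d_- .
\]
This equals $G_\pm$ next to the resonators, so $\Psi$ is smooth on $\R^3$. It vanishes for $|x|\le5/4$ and equals $v$ for $|x|\ge3a$.

\smallskip
\emph{The estimates.} The residual $\rho$ is supported where one of the cut-offs is not locally constant. Write $\supp\nabla\chi_\pm=K'_\pm\cup K''_\pm$ with compact sets $K'_\pm\subset Z_\pm$ and $K''_\pm\subset Z_\mp$. The following table lists all the sets $K_i\subset U_i$, in the variable of the region concerned. It also gives a bound $\gamma_i$ for $\Psi$ on $U_i$ and a bound for $\rho$ on $K_i$.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{l|c|c|c|c}
\text{region} & K_i & U_i & \gamma_i & |\rho|\lesssim\\ \hline
\text{exterior} & \supp\nabla\eta_0 & \frac98<|x|<2 & 1 & e^{-L/4}\\
\text{exterior} & \supp\nabla\eta_\infty & \frac{3a}2<|x|<4a & 1 & e^{-(D+1)L}\\
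\text{exterior} & \supp\nabla\eta_\pm & \frac13<r<\frac54 & e^{3C_2L} & e^{-(3C_2+1)L}\\
\text{copy} & K'_\pm & Z_\pm & c\,e^{-(D+1)L} & c^{-1}e^{DL}\\
\text{copy} & K''_\pm & Z_\mp & c\,e^{DL} & c^{-1}e^{-(D+1)L}\\
\text{copy} & \supp\nabla\eta_\pm & \frac13<r<\frac54 & c\,e^{3C_2L} & c^{-1}e^{-(3C_2+1)L}\\
\text{core} & \frac R2\le r\le\frac{3R}4 & \frac R3<r<R & 1 & e^{-\Gamma k/5}
\end{array}
\]
The first two rows follow from \eqref{size} and \eqref{cancel}, and the third from \eqref{own} and \eqref{defect}. In the three rows for the copy, the bounds on $\rho$ follow from \eqref{copyres}, \eqref{Fsize} and \eqref{tail}. The bounds on $\Psi$ there follow from \eqref{size} and \eqref{own}, since the second term of \eqref{copy} is at most $c^{-1}$ times a moderate quantity. The last row was obtained above.

In every row $\gamma_i\ge1$, and the product of the last two entries is at most $e^{-L/4}$. This proves Proposition \ref{test}, and with it Theorem \ref{main}. \qed

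\section{Proof of Theorem \ref{lossless}}

We let $t$ be complex. For a standard object, the scattering problem with the index $n_k+t\sigma_k$ is a Fredholm equation of index zero that depends holomorphically on $t$. Let $\Im t\ge0$, so that the medium is passive. A solution with no incident wave then has zero far field, by the flux identity, and it vanishes by Rellich's lemma and unique continuation, see \cite{CK}. Hence $u_t^\infty$ is holomorphic in a neighborhood of the closed upper half-plane.

Fix $\theta$ and put $h(t)=\Im u_t^\infty(\theta,\theta)$. As in \eqref{optical},
\[
k\|u_t^\infty(\cdot,\theta)\|^2_{L^2(\Sp)}\le4\pi h(t)\qquad\text{for }\Im t\ge0 .
\]
So $h$ is a nonnegative harmonic function in the upper half-plane, continuous up to the real axis. Such a function dominates the Poisson integral of its boundary values. At $t=i$ we have the medium of Theorem \ref{main}, and therefore
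\[
\frac1{2\pi}\int_{-1}^1h(t)\,dt\le\frac1\pi\int_\R\frac{h(t)}{1+t^2}\,dt\le h(i)\le e^{-\Lambda k}.
\]
Integrating over $\theta$, we obtain
\[
\int_{-1}^1\|u_t^\infty\|^2_{L^2(\Sp\times\Sp)}\,dt\le\frac{32\pi^3}{k}\,e^{-\Lambda k}\le e^{-\Lambda k}.
\]
The last statement of the theorem follows from Chebyshev's inequality. \qed

\section{Appendix}

It remains to prove Lemma \ref{poles} and Lemma \ref{layer}.

\subsection{Proof of Lemma \ref{poles}}

By compactness and connectedness, there are $\delta\in(0,1)$ and an integer $p$ such that every $y\in K$ is joined to $z$ by points $y=x_0,\dots,x_p=z$ with $|x_{j+1}-x_j|\le\delta$ and $B(x_j,4\delta)\subset O$.

Suppose that $\psi_j\in\mathcal M(x_j,\ell_j)$ with $\ell_j\ge\ell$. On $\partial B(x_{j+1},2\delta)$ we have $\delta\le|x-x_j|\le3\delta$, so $|\psi_j|\le e^{C\ell_j}$ there by \eqref{bessel}. Expand $\psi_j=\sum H_lY_l$ at $x_{j+1}$ outside this sphere. By \eqref{outgoing} and \eqref{bessel},
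\[
\|Y_l\|\le(2l+1)(2\delta)^{l+1}e^{C\ell_j},\qquad |H_lY_l|\le(2l+1)2^{-l}e^{C\ell_j}\ \text{ on }B\setminus O .
\]
We truncate the series at the degree $C'\ell_j$, with $C'$ so large that the error on $B\setminus O$ is at most $e^{-\ell}/p$. The truncated sum $\psi_{j+1}$ belongs to $\mathcal M(x_{j+1},C''\ell_j)$. The constants depend only on the geometry, so $p$ such steps prove the lemma. \qed

\subsection{Proof of Lemma \ref{layer}}

Put $A=b_1+1$, and let $\mathcal K$ be the set of $k>0$ such that
\[
A^2k^2=\lambda(\lambda+1)\qquad\text{for some }\lambda\in\tfrac12+\mathbb N .
\]
This sequence has bounded gaps. We index the degrees by $\nu=l+\frac12$. For large $k$, the degrees $b_0k\le l\le b_1k$ satisfy $b_0k\le\nu\le\lambda$. In expressions $e^{\pm Ck}$, the constant $C$ depends only on $b_0$ and $b_1$, while the lower bound on $k$ may depend on $\Gamma$. We write $[f,g]=fg'-f'g$.

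\smallskip
\emph{Step 1: a general bound.} Let $U$ be a real solution of \eqref{ode}, with $w>0$ and any $\nu\ge1/2$. Put $\varpi=(\nu^2+k^2w)^{1/2}$ and $\mathcal E=U'^2+\varpi^2U^2$. Then $\mathcal E'=4\nu^2UU'+2\varpi\varpi'U^2$, and hence
\begin{equation}\label{gronwall}
|\mathcal E'|\le2\Big(\nu+\frac{|\varpi'|}{\varpi}\Big)\mathcal E .
\end{equation}
Since $|\varpi'|/\varpi\le|w'|/(2w)$, this gives \eqref{low} for every $w$ that is $C^1$-close to a fixed positive profile.

\smallskip
\emph{Step 2: one well.} For $w=A^2\sech^2s$, equation \eqref{ode} is the associated Legendre equation in the variable $\tanh s$. For every $\nu$ in our range it has the solution
\[
f_\nu(s)=(\sech s)^\nu\,P_\nu(\tanh s),\qquad P_\nu=C^{(\nu+1/2)}_{\lambda-\nu}\big/\,C^{(\nu+1/2)}_{\lambda-\nu}(1).
\]
Here $P_\nu$ is a normalized Gegenbauer polynomial. It has degree $\lambda-\nu$, it is even or odd, and $|P_\nu|\le1$ on $[-1,1]$, see \cite[\S18.14]{DLMF}. By Markov's inequality, $|P_\nu'|\le\lambda^2$ there.

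Recall that, for fixed intervals $I\subset I'$ and every polynomial $P$,
\begin{equation}\label{poly}
\sup_{I'}|P|\le C^{1+\deg P}\|P\|_{L^2(I)} ,
\end{equation}
as one sees by expanding $P$ in the Legendre polynomials of $I$. Since $P_\nu(1)=1$, this gives $\|f_\nu\|_{L^2(-1,1)}\ge e^{-Ck}$. By \eqref{gronwall}, the Cauchy data of $f_\nu$ at $0$ have size at least $e^{-Ck}$. We can thus choose a real solution $g_\nu$ with $[f_\nu,g_\nu]=1$ whose Cauchy data at $0$ are at most $e^{Ck}$. On each half-line, $\varpi$ is monotone and lies between $b_0k$ and $Ck$. So \eqref{gronwall} and the formula for $f_\nu$ yield
\begin{equation}\label{fg}
|f_\nu|+|f_\nu'|\le e^{Ck-\nu|s|},\qquad |g_\nu|+|g_\nu'|\le e^{Ck+\nu|s|}\qquad(s\in\R).
\end{equation}

We claim that, for every real vector $\xi=(\xi_\nu)$,
\begin{equation}\label{independent}
|\xi|\le e^{Ck}\|\phi\|_{L^2(-1,1)},\qquad\text{where }\phi=\sum_\nu\xi_\nu f_\nu^2 .
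\end{equation}
Indeed, for two indices $\nu$ and $\iota$, the differential equations give
\[
\big([f_\nu,f_\iota]\,[f_\nu,g_\iota]\big)'=(\iota^2-\nu^2)\,[f_\nu^2,f_\iota g_\iota],\qquad [f_\iota^2,f_\iota g_\iota]=f_\iota^2 .
\]
We integrate over $\R$. The boundary terms vanish by \eqref{fg}, and we obtain
\[
2\int_\R\phi\,(f_\iota g_\iota)'\,ds=\xi_\iota\int_\R f_\iota^2\,ds .
\]
Hence $|\xi|\le e^{Ck}\int_\R|\phi|$. Moreover, $\phi=\sech s\cdot P(\sech^2s)$ with a polynomial $P$ of degree at most $\lambda$. Thus $\int_\R|\phi|\le\pi\sup_{[0,1]}|P|$, and \eqref{independent} follows from \eqref{poly}.

\smallskip
\emph{Step 3: tuning the well.} Fix $\zeta\in C_c^\infty(-2,2)$ with $\zeta\ge0$ and $\zeta=1$ on $[-1,1]$. Replace $w$ by $w+k^{-2}Q$, where $Q=\zeta\sum_\iota\xi_\iota f_\iota^2$. Write the Cauchy data of a solution as $\alpha_1$ times those of $f_\nu$ plus $\alpha_2$ times those of $g_\nu$. Then
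\[
\begin{pmatrix}\alpha_1\\ \alpha_2\end{pmatrix}'=Q\begin{pmatrix}f_\nu g_\nu&g_\nu^2\\-f_\nu^2&-f_\nu g_\nu\end{pmatrix}\begin{pmatrix}\alpha_1\\ \alpha_2\end{pmatrix}.
\]
Let $\Theta_\nu$ be the transfer matrix of this system across $[-2,2]$. For $|\xi|\le e^{-Ck}$,
\[
\|\Theta_\nu-I\|\le e^{Ck}|\xi|,\qquad (\Theta_\nu)_{21}=-(\mathcal G\xi)_\nu+\mathcal R_\nu(\xi),\qquad |\mathcal R(\xi)|\le e^{Ck}|\xi|^2,
\]
where $\mathcal G_{\nu\iota}=\int\zeta f_\nu^2f_\iota^2$. By \eqref{independent}, $\|\mathcal G^{-1}\|\le e^{Ck}$. Let $\tau=(\tau_\nu)$ be real with $|\tau|\le e^{-C'k}$, for a suitable $C'=C'(b_0,b_1)$. Then $\xi\mapsto\mathcal G^{-1}(\mathcal R(\xi)-\tau)$ maps the ball of radius $2\|\mathcal G^{-1}\|\,|\tau|$ into itself. By Brouwer's theorem, there is $\xi$ such that
\begin{equation}\label{tuned}
(\Theta_\nu)_{21}=\tau_\nu,\qquad |\xi|+\|\Theta_\nu-I\|\le e^{Ck}|\tau|\qquad\text{for all }\nu .
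\end{equation}

Now put
\[
S:=30\,\Gamma/b_0,\qquad X:=e^{2\Gamma k},\qquad \Sigma(t):=\begin{pmatrix}1&0\\t&1\end{pmatrix},
\]
so that $e^{-2\nu S}\le X^{-30}$. We use the well on $[-S,S]$, with the basis $\hat f_\nu=e^{\nu S}f_\nu$, $\hat g_\nu=e^{-\nu S}g_\nu$. Let $\mathcal F_\nu(s)$ be the matrix whose columns are the Cauchy data of this basis. It has determinant one, and $\|\mathcal F_\nu(\pm S)\|\le e^{Ck}$ by \eqref{fg}. In the new basis $\Theta_\nu$ becomes a matrix $\widehat\Theta_\nu$ with the same diagonal. Its lower left entry is multiplied by $e^{2\nu S}$, and its upper right entry by $e^{-2\nu S}$.

Given real numbers $|t_\nu|\le X^8$, we apply \eqref{tuned} with $\tau_\nu=e^{-2\nu S}t_\nu$. If $\Gamma$ is large, we obtain
\begin{equation}\label{shear}
\|\widehat\Theta_\nu-\Sigma(t_\nu)\|\le X^{-21},\qquad \|Q\|_{C^m}\le C_mX^{-21}.
\end{equation}
For the second bound, note that each derivative of $f_\nu$ on $[-2,2]$ is bounded by a power of $k$, by \eqref{ode}.

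\smallskip
\emph{Step 4: three wells.} Let $w_*$ consist of three copies of the well on $[-S,S]$, with an interval of length one before, between and after them. Then $T=6S+4\le200\,\Gamma/b_0$ for large $\Gamma$. On the four unit intervals we choose $w_*$ smooth and positive, with the required form near $0$ and $T$, and with $w_*\le b_0^2/2$ on the two middle ones. This is possible because $A^2\sech^2S$ is small. If each well is tuned as in Step 3, then
\begin{equation}\label{chain}
\mathcal T_l(w)=B_3\,\widehat\Theta^{(3)}B_2\,\widehat\Theta^{(2)}B_1\,\widehat\Theta^{(1)}B_0 ,
\end{equation}
where we omit the index $\nu$. The matrices $B_j\in SL_2(\R)$ are products of $\mathcal F(S)$, $\mathcal F(-S)^{-1}$ and the transfer matrices of the unit intervals. They do not depend on the tuning, and $\|B_j\|\le e^{Ck}$ by \eqref{gronwall}. We claim that
\begin{equation}\label{transversal}
|(B_1)_{12}|,\ |(B_2)_{12}|\ge e^{-Ck}.
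\end{equation}

First, $gg'\ge0$ at $s=S$. To see this, fix $S_0>0$ with $A^2\sech^2S_0\le b_0^2/2$. On $[S_0,S]$ the function $gg'$ is increasing, by \eqref{ode}. If it were negative at $S$, then $|g|$ and $|g'|$ would decrease on $[S_0,S]$, and they would be at most $e^{Ck}$ at $S$. For large $\Gamma$, this contradicts $[f,g]=1$ and \eqref{fg}. In the same way, $gg'\le0$ at $s=-S$.

Each entry in \eqref{transversal} is the Wronskian of the solution $\hat g$ of one well, continued across the unit interval, with the solution $\hat g$ of the next well. Call them $g_1$ and $g_2$. After changing signs, we have $g_1,g_1'\ge0$ at the left end of the interval, and $g_2\ge0\ge g_2'$ at the right end. Both Cauchy data have size at least $e^{-Ck}$, because $\det\mathcal F=1$ and $\|\mathcal F(\pm S)\|\le e^{Ck}$. On the interval, $\nu^2-k^2w_*\ge\nu^2/2\ge1$. Hence at the right end both $g_1$ and $g_1'$ are at least $e^{-Ck}$, and there
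\[
|[g_1,g_2]|=g_1|g_2'|+g_1'g_2\ge e^{-Ck}.
\]
This proves \eqref{transversal}. We take $\Gamma$ so large that the bounds on the $B_j$ hold with $C=\Gamma/4$.

\smallskip
\emph{Step 5: the choice of the shears.} Fix $l$ and put $M'=B_3^{-1}M_lB_0^{-1}$, so that $\|M'\|\le X/2$. Since $\det M'=1$, we have $|M'_{11}|+|M'_{12}|\ge X^{-1}$. Hence, for a suitable sign, the matrix
\[
M''=M'\begin{pmatrix}1&\pm X^{-3}\\0&1\end{pmatrix}
\]
has an upper right entry $b$ with $|b|\ge X^{-4}$. Also $\|M''\|\le X$ and $\|M''-M'\|\le X^{-2}$.

The upper right entry of $B_2\Sigma(t)B_1$ is $(B_2B_1)_{12}+t\,(B_2)_{12}(B_1)_{12}$. By \eqref{transversal}, it equals $b$ for some $t=t^{(2)}$ with $|t^{(2)}|\le X^2$. Put $V=B_2\Sigma(t^{(2)})B_1$, so that $\|V\|\le X^3$. Every matrix $V\in SL_2(\R)$ with $V_{12}=b$ factors as
\[
V=\Sigma(V_{22}/b)\begin{pmatrix}0&b\\-1/b&0\end{pmatrix}\Sigma(V_{11}/b).
\]
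Applying this to $V$ and to $M''$, we get $M''=\Sigma(t^{(3)})\,V\,\Sigma(t^{(1)})$ with $|t^{(1)}|,|t^{(3)}|\le X^8$.

We tune the three wells to these values, for all $l$ at once. By \eqref{shear} and \eqref{chain},
\[
\|\mathcal T_l(w)-B_3M''B_0\|\le Ce^{\Gamma k}X^{16}X^{-21},\qquad \|B_3M''B_0-M_l\|\le e^{\Gamma k/2}X^{-2}.
\]
This gives \eqref{band}. The bound on $w-w_*$ is contained in \eqref{shear}, and \eqref{low} was proved in Step 1. \qed

\end{document}
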